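# Pointwise dimension of hyperbolic measures: general maps and optimal regularity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that the Eckmann-Ruelle conjecture holds for all $C^{1+\alpha}$ maps. The map need not be invertible, its critical set is arbitrary, and it may act on a manifold or, if its derivative is compact, on a separable Banach space. Every compactly supported ergodic hyperbolic measure of such a map is exact dimensional and has asymptotic product structure. Exact dimensionality also holds for semiflows.

We then show that the Hölder condition is optimal. For every modulus of continuity that is not Hölder, we construct an area-preserving diffeomorphism of the two-torus whose derivative has this modulus, together with an ergodic hyperbolic measure whose lower and upper pointwise dimensions are $0$ and $2$. In particular, the conjecture is false for $C^1$ diffeomorphisms.

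## 1. Introduction

This paper determines how much smoothness the Eckmann-Ruelle conjecture requires, and shows that it requires neither invertibility nor a finite-dimensional phase space.

The *lower* and *upper pointwise dimensions* of a Borel probability measure $\mu$ at a point $p$ are
$$\underline d(p)=\liminf_{r\to0}\frac{\log\mu(B(p,r))}{\log r},\qquad \overline d(p)=\limsup_{r\to0}\frac{\log\mu(B(p,r))}{\log r}.$$
The measure is *exact dimensional* if both are almost everywhere equal to the same constant. The conjecture grew out of the survey [10]. It asserts this property for ergodic invariant measures without zero Lyapunov exponents.

Young [24] proved it for surface diffeomorphisms. Ledrappier and Young [15] showed that the conditional measures on stable and unstable manifolds have exact dimensions $d^s$ and $d^u$, and bounded $\overline d$ in terms of them. Barreira, Pesin, and Schmeling [3] settled the case of $C^{1+\alpha}$ diffeomorphisms: a hyperbolic measure has asymptotic product structure and exact dimension $d^s+d^u$.

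Their theorem has since been extended in several directions. Following the entropy formula of Qian and Xie [21], Shu [22] treated $C^2$ endomorphisms of compact manifolds under a nondegeneracy assumption on the derivative. Liu and Xie [16] treated random diffeomorphisms, and Brown and Lee [7] stationary measures. Ben Ovadia and Rodriguez Hertz [4] proved that $\underline d\ge d^s+d^u$ for diffeomorphisms even when zero exponents are present. Tong [23] proved the conjecture for $C^1$ diffeomorphisms when the whole Oseledets splitting is dominated.

To our knowledge, two questions remained open. The first concerns maps with unrestricted critical sets and infinite-dimensional systems such as dissipative parabolic equations. The latter were among the original motivations, and their entropy theory was developed by Blumenthal and Young [5], among others. The second question is whether the Hölder condition is needed in the absence of domination. The stable manifold theorem fails in class $C^1$ ([20], [6]), and there is a counterexample to exact dimensionality among Hölder homeomorphisms [19], but neither fact decides the matter. We answer both questions in §3.

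Our proof of exact dimensionality uses neither invariant manifolds nor holonomies. We compute how much information is needed to specify the itinerary of a point whose position is known to within $e^{-n}$. The upper estimate is a coding argument based on a pointwise inequality from information theory (see [1]). Tong [23, Part 3] used this inequality in a closely related way to bound partial entropies. The lower estimate is an information-theoretic form of a counting argument in [15].

The counterexample consists of nested small horseshoes, in the spirit of Downarowicz and Newhouse [9]. We produce them near an anti-integrable limit in the sense of [2].

## 2. Preliminaries

2.1. *Standing assumptions.* Let $U$ be an open subset of a separable Banach space $X$, and let $f\colon U\to X$ have a locally $\alpha$-Hölder derivative. Let $\mu$ be an ergodic $f$-invariant Borel probability measure with compact support $K\subset U$. We assume that the operator $d_pf$ is compact for every $p\in K$. Note that $f(K)=K$ and that $f|K$ is Lipschitz.

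This setting includes every $C^{1+\alpha}$ map of a Riemannian manifold with a compactly supported ergodic measure. Indeed, embed the manifold in a Euclidean space and precompose the map with the retraction of a tubular neighborhood. This changes neither the pointwise dimensions nor the finite Lyapunov exponents.

Let $\Omega$ be the compact space of sequences $x=(x_j)_{j\in\mathbb Z}$ in $K$ with $f(x_j)=x_{j+1}$. Let $T$ be the shift on $\Omega$, and $\nu$ the ergodic $T$-invariant measure for which $x_0$ has law $\mu$. We denote its entropy by $h$ and put
$$\Delta_j(x,y)=\|x_j-y_j\|.$$

2.2. *Hyperbolic measures.* A measurable function $C>0$ on $\Omega$ is *tempered* if $n^{-1}\log C(T^nx)\to0$ almost everywhere as $n\to\pm\infty$. Write $D^n_x=d_{x_0}f^n$. We use the multiplicative ergodic theorem for compact, possibly noninjective, operators.

PROPOSITION 1 ([12], [11]). *There are real numbers $\lambda_1>\lambda_2>\cdots$, either finitely many (possibly none) or tending to $-\infty$, and for each $k$ a measurable splitting*
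$$X=E_1(x)\oplus\dots\oplus E_k(x)\oplus F_k(x)$$
*into closed subspaces, with projections of tempered norm, such that for almost every $x$:*

1. *$E_i(x)$ has finite dimension, $D^1_x$ maps it isomorphically onto $E_i(Tx)$, and $n^{-1}\log\|D_x^nv\|\to\lambda_i$ as $n\to\pm\infty$ for nonzero $v\in E_i(x)$;*
2. *$D^1_xF_k(x)\subset F_k(Tx)$, and $\limsup_{n\to+\infty} n^{-1}\log\|D_x^nv\|\le\lambda_{k+1}$ for $v\in F_k(x)$, where $\lambda_{k+1}=-\infty$ if there are only $k$ numbers.*

We call the $\lambda_i$ the *exponents*. Let $c$ be the multiplicity of the exponent $0$, and $\lambda_u$ the smallest positive exponent ($\lambda_u=\infty$ if there is none). The measure is *hyperbolic* if $c=0$. Vectors with growth rate $-\infty$ are allowed.

The *stable* and *unstable sets* of $x\in\Omega$ are
$$W^s(x)=\Big\{y:\limsup_{j\to+\infty}\tfrac1j\log\Delta_{j}(x,y)<0\Big\},\qquad W^u(x)=\Big\{y:\limsup_{j\to+\infty}\tfrac1j\log\Delta_{-j}(x,y)<0\Big\}.$$
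A measurable partition $\zeta$ of $\Omega$ is *subordinate* to $W^u$ if, after a null set is removed, every unstable set is a union of countably many atoms of $\zeta$. We write $\mu^u_x$ for the image of the conditional measure $\nu_{\zeta(x)}$ under $y\mapsto y_0$. The measures $\mu^s_x$ are defined in the same way. For diffeomorphisms, the partitions used in [15] and [3] are subordinate in this sense, since their atoms have nonempty interior in second countable leaves.

2.3. *Facts about information.* For a countable partition $\beta$ and a measurable partition $\gamma$, put
$$I(\beta|\gamma)(x)=-\log\nu_{\gamma(x)}(\beta(x)),\qquad H(\beta|\gamma)=\int I(\beta|\gamma)\,d\nu .$$
We omit $\gamma$ when it is trivial. The chain rule reads
$$I(\beta\vee\beta'|\gamma)=I(\beta|\gamma)+I(\beta'|\beta\vee\gamma).$$
We write $\mathcal P[s,t)=\bigvee_{s\le j<t}T^{-j}\mathcal P$, and similarly for other intervals. All asymptotic relations between information functions are understood pointwise, almost everywhere, as $n\to\infty$.

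PROPOSITION 2. *Let $\beta_n,\beta_n'$ be countable partitions and $\gamma_n,\gamma'_n$ measurable partitions.*

a. *Let $q_n$ assign measurably to each atom of $\gamma_n$ nonnegative weights on the atoms of $\beta_n$, with sum at most $1$. Then*
$$I(\beta_n|\gamma_n)(x)\le-\log q_n(\beta_n(x)|\gamma_n(x))+o(n).$$

b. *$I(\beta_n|\gamma_n\vee\gamma_n')\le I(\beta_n|\gamma_n)+o(n)$.*

c. *At almost every point where $I(\beta_n'|\gamma_n)=o(n)$, we have $I(\beta_n|\beta_n'\vee\gamma_n)=I(\beta_n|\gamma_n)+o(n)$.*

d. *Suppose that all $\gamma_n$ refine a measurable partition $\gamma$, each atom of which is covered (mod $0$) by countably many atoms of a measurable partition $\zeta$. Then $I(\beta_n|\zeta\vee\gamma_n)=I(\beta_n|\gamma_n)+o(n)$.*

e. *If $\mathcal P$ is a generator of finite entropy and $s<t$, then $I(\mathcal P[sn,tn))=(t-s)hn+o(n)$.*

*Proof.* The function $q_n\exp I(\beta_n|\gamma_n)$ has integral at most $1$. By the Borel-Cantelli lemma it is eventually at most $n^2$. This proves (a), and (b) is a special case.

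For (c), expand $I(\beta_n\vee\beta_n'|\gamma_n)$ in both orders and use (b). In (d) we have $\zeta\vee\gamma=\beta\vee\gamma$ (mod $0$) for a fixed countable partition $\beta$. Since $I(\beta|\gamma)$ is finite, (b) and (c) apply.

Statement (e) is the Shannon-McMillan-Breiman theorem for moving windows. The lower bound follows from (b) and Birkhoff's theorem by conditioning on $\mathcal P(-\infty,sn)$. The upper bound follows by applying (a) to the $k$-step Markov approximations of the process and letting $k\to\infty$. □

If $\mathcal P$ has finite entropy and refines a generator $\mathcal Q$, then (e) gives $I(\mathcal P[sn,tn)|\mathcal Q[sn,tn))=o(n)$. Hence these two blocks are interchangeable, up to $o(n)$, in either argument of $I$. Adding or deleting an end symbol of a block also costs $o(n)$. We use both facts freely.

## 3. Main Theorem

MAIN THEOREM. *Under the standing assumptions of §2.1, there are finite numbers $d^s$ and $d^u$ with the following properties.*

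1. *Partitions subordinate to $W^s$ and $W^u$ exist. For any such partitions and $\nu$-almost every $x$,*
$$\lim_{r\to0}\frac{\log\mu^s_x(B(x_0,r))}{\log r}=d^s,\qquad \lim_{r\to0}\frac{\log\mu^u_x(B(x_0,r))}{\log r}=d^u .$$

2. *For $\mu$-almost every $p$,*
$$d^s+d^u\le\underline d(p)\le\overline d(p)\le d^s+d^u+c.$$
*In particular, if $\mu$ is hyperbolic, then it has exact dimension $d^s+d^u$, and for every $\delta>0$, almost every $x$, and all small $r$,*
$$r^{\delta}\le\frac{\mu(B(x_0,r))}{\mu^s_x(B(x_0,r))\,\mu^u_x(B(x_0,r))}\le r^{-\delta}.\tag{1}$$

3. *Suppose that $f|K$ is the time-one map of a continuous semiflow on $K$ that preserves $\mu$, and that almost every orbit is a $C^1$ curve with nowhere vanishing velocity. Then $\underline d\ge d^s+d^u+1$ almost everywhere. If moreover $c=1$, then $\mu$ has exact dimension $d^s+d^u+1$.*

By a *modulus* we mean a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is *Hölder* if $\omega(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$. A map is of class $C^{1,\omega}$ if its derivative has modulus of continuity $O(\omega)$.

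SHARPNESS THEOREM. *Let $\omega$ be a modulus that is not Hölder. There is an area-preserving $C^{1,\omega}$ diffeomorphism of $\mathbb T^2$ with an ergodic hyperbolic measure for which $\underline d=0$ and $\overline d=2$ almost everywhere.*

COROLLARY. *The Eckmann-Ruelle conjecture holds for $C^{1,\omega}$ diffeomorphisms of compact manifolds if and only if $\omega$ is Hölder.*

*Remarks.* 1. The proof gives the Ledrappier-Young formula in the integrated form
$$d^u=\int_0^\infty(h-h_{1/s})\,ds,\qquad d^s=\int_{-\infty}^0(h-h_{1/s})\,ds .\tag{2}$$
Here $h_\lambda$ is the partial entropy along the strong unstable ($\lambda>0$) or strong stable ($\lambda<0$) sets of rate $\lambda$. It is defined in §5 and is constant between consecutive exponents.

2. Exact dimensionality can fail when there are zero exponents [14]. Compactness of the derivative cannot be dropped either. On a subset of $\mathbb R\times\ell^2$, consider
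$$f(z,v)=(3z-2a(z),\;Bv+a(z)e_0),\qquad Be_j=\frac{w_{j+1}}{w_j}e_{j+1},$$
where $a=0$ near $[0,\frac13]$, $a=1$ near $[\frac23,1]$, $w_0=1$, and $w_{j+1}/w_j\in\{\frac12,\frac14\}$. This map is locally affine and uniformly hyperbolic. Its Bernoulli measure is the product of the Cantor measure and the law of $\sum a_jw_je_j$, with independent fair digits $a_j\in\{0,1\}$. The second factor gives mass $2^{-j-1}$ to open balls of radius $w_j$ centered in its support. So the pointwise dimension does not exist if $j^{-1}\log w_j$ has no limit.

3. The measure in the Sharpness Theorem has zero entropy. Its product with area, under the product of the map with a hyperbolic toral automorphism, is a counterexample of positive entropy on $\mathbb T^4$. We do not decide whether a finite-dimensional $C^1$ counterexample can be uniformly hyperbolic.

## 4. Construction of special partitions

We first replace balls by partitions. The covering argument below is classical [18], and the random construction comes from [8].

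PROPOSITION 3. *There are $D>0$ and Borel partitions $\mathcal A_n$ of $K$ into at most $e^{Dn}$ sets of diameter at most $4e^{-n}$ such that, for $\mu$-almost every $p$ and all large $n$,*
$$K\cap B(p,n^{-3}e^{-n})\subset\mathcal A_n(p).\tag{3}$$

*Proof.* The union over $p\in K$ of the images of the unit ball under $d_pf$ is totally bounded. Hence there is $N_0$ such that, for all small $r$ and all $p\in K$, the set $f(K\cap B(p,r))$ is covered by $N_0$ balls of radius $r/2$ centered in $K$. Since $f(K)=K$, iteration shows that $K$ has an $e^{-n}$-net with at most $e^{Dn}$ points, for some $D$.

Put $r=e^{-n}$ and $\rho=n^{-3}r$. Choose $R$ uniformly in $[r,2r]$ and, independently, a uniformly random order on the net. Assign each point of $K$ to the first net point within distance $R$.

Fix $p$ and label the net $z_1,z_2,\dots$ by increasing distance from $p$. Let $z_i$ be the first point in the random order with $\|z_i-p\|\le R+\rho$. It precedes $z_1,\dots,z_{i-1}$, and if (3) fails then $\|z_i-p\|>R-\rho$. Thus (3) fails with probability at most
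$$\sum_i\frac{2\rho}{ri}\le 2n^{-3}(1+Dn).$$
By Fubini's theorem, for some realization the set where (3) fails has $\mu$-measure at most this number. The Borel-Cantelli lemma finishes the proof. □

We regard $\mathcal A_n$ as a partition of $\Omega$ through $x\mapsto x_0$, and call $x$ *$n$-interior* if $x_0$ satisfies (3). Almost everywhere, $\underline d(x_0)$ and $\overline d(x_0)$ are the lower and upper limits of $I(\mathcal A_n)(x)/n$. The same relation holds between $\mu^u_x$ and $I(\mathcal A_n|\zeta)$, and likewise for $\mu_x^s$.

Since $f|K$ is Lipschitz and $K$ has finite box dimension, $h$ is finite. By [13] we may fix a finite generator $\mathcal Q$ of $(T,\nu)$.

The next statement contains all the remaining geometry that we need.

PROPOSITION 4. *Let $\lambda^-<\lambda^+$ be real numbers that are not exponents. Let $\pi_x$ be the Oseledets projection onto the sum of the spaces $E_i(x)$ with $\lambda^-<\lambda_i<\lambda^+$. There is a tempered function $\ell(x)\ge\max\{1,\|\pi_x\|\}$ such that the following holds for almost every $x$.*

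*Say that $y\in\Omega$ shadows $x$ on $[a,b]$ if $\Delta_i(x,y)\le1/\ell(T^ix)$ for $a\le i\le b$. If both $y$ and $z$ do so, then for $a\le j\le b$,*
$$\begin{aligned}\Delta_j(y,z)\le\max\big\{&\ell(T^ax)e^{\lambda^-(j-a)}\Delta_a(y,z),\ \ \ell(T^bx)e^{\lambda^+(j-b)}\Delta_b(y,z),\\ &\ell(T^jx)\|\pi_{T^jx}(y_j-z_j)\|\big\}.\end{aligned}\tag{4}$$

*Proof.* Let $k$ be the number of exponents above $\lambda^-$. Choose $\chi>0$ so that no exponent is within $2\chi$ of $\lambda^\pm$. Define Lyapunov norms by
$$|v|_x=\sup_{n\in\mathbb Z}e^{-\lambda_in-\chi|n|}\|D^n_xv\|\ \text{ on }E_i(x),\qquad |v|_x=\sup_{n\ge0}e^{-(\lambda^--\chi)n}\|D^n_xv\|\ \text{ on }F_k(x).$$
Extend them to $X$ by taking the maximum over the $k+1$ components.

On each nonzero summand, the best constant $C_*(x)$ in $|v|_x\le C_*(x)\|v\|$ is finite, by the uniform boundedness principle. The definitions show that $\log C_*-\log C_*\circ T$ is bounded above. By Birkhoff's theorem, $n^{-1}\log C_*\circ T^n$ therefore has almost sure limits as $n\to\pm\infty$. These limits are $0$, because the sequence tends to $0$ in measure. As the projections are tempered, we obtain
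$$\frac{\|v\|}{k+1}\le|v|_x\le C(x)\|v\|$$
with $C$ tempered.

Write $v=v^++v^0+v^-$, where $v^0=\pi_xv$ and $v^-\in F_k(x)$. The operator $D^1_x$ multiplies $|v^+|$ by at least $e^{\lambda^++\chi}$, $|v^0|$ by a factor in $[e^{\lambda^-+\chi},e^{\lambda^+-\chi}]$, and $|v^-|$ by at most $e^{\lambda^--\chi}$. Choose $\theta>0$ with
$$e^{\lambda^\pm-\chi}+\theta\le e^{\lambda^\pm}\le e^{\lambda^\pm+\chi}-\theta.$$

Put $v_i=y_i-z_i$ and measure it in the norm at $T^ix$. Take a tempered function $\ell$ that exceeds $\|\pi_x\|$, $(k+1)C(x)$, and a sufficiently large constant multiple of $C(Tx)^{1/\alpha}$. The Hölder condition then gives
$$|v_{i+1}-D^1_{T^ix}v_i|\le\theta|v_i|\qquad(a\le i<b).$$
There are three cases.

If $|v_j|=|v_j^+|$ and $j<b$, then $|v^+_{j+1}|\ge e^{\lambda^+}|v_j|\ge\max\{|v^0_{j+1}|,|v^-_{j+1}|\}$. The same case thus occurs at $j+1$, and induction gives $|v_j|\le e^{\lambda^+(j-b)}|v_b|$.

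If $|v_j^-|>\max\{|v_j^+|,|v_j^0|\}$ and $j>a$, then $|v_j|\le e^{\lambda^-}|v_{j-1}|$. The same case occurs at $j-1$, since otherwise $|v_j^+|$ or $|v_j^0|$ would be at least $e^{\lambda^-}|v_{j-1}|$. Induction gives $|v_j|\le e^{\lambda^-(j-a)}|v_a|$.

In the remaining case $|v_j|=|v_j^0|$. Returning to the original norm yields (4). □

We call $(\lambda^-,\lambda^+)$ a *gap* if $[\lambda^-,\lambda^+]$ contains no exponent. In this case the last term in (4) vanishes. The next construction is Mañé's [17].

PROPOSITION 5. *Let $\ell$ be as in Proposition 4. There are sets $\Gamma$ of measure arbitrarily close to $1$ with the following properties. The function $\ell$ is bounded on $\Gamma$ by a constant $L$. Moreover, there is a countable partition $\mathcal P$ of finite entropy, refining $\mathcal Q$ and $\{\Gamma,\Omega\setminus\Gamma\}$, such that whenever $T^ax,T^bx\in\Gamma$, every $y\in\mathcal P[a,b](x)$ shadows $x$ on $[a,b]$.*

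*Proof.* Let $\Gamma=\{x:\ell(T^ix)\le Le^i\text{ for all }i\ge0\}$ with $L$ large, and let $\kappa\ge1$ be a Lipschitz constant of $f|K$. Partition $\Gamma$ by the first return time $R$. Then cut each set $\{R=k\}$ into pieces of $\Delta_0$-diameter at most $(e\kappa)^{-k}/L$. By Proposition 3, $e^{O(k)}$ pieces suffice. Since $R$ is integrable, the resulting partition has finite entropy.

Two points in the same piece shadow each other on $[0,k]$. Add the atom $\Omega\setminus\Gamma$, take the join with $\mathcal Q$, and concatenate returns. □

We always take $\nu(\Gamma)>1/2$ and put $L'=L\max\{1,\operatorname{diam}K\}$. A time $j$ with $T^jx\in\Gamma$ is a *visit*. By Birkhoff's theorem, for $t>0$ the last visit before $tn$ is $tn-o(n)$. We discard an invariant null set so that (4) is always available and every orbit has infinitely many visits in both directions.

We will use the following criterion for measurability. Suppose that an equivalence relation is closed on each of the compact sets $G_1\subset G_2\subset\cdots$, where $\nu(G_k)\to1$. Then its classes form a measurable partition (mod $0$). Indeed, intersect the $G_k$ with the closures of the sets in a countable base. The saturations of these intersections in $\bigcup G_k$ are $\sigma$-compact, and they separate the classes.

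PROPOSITION 6. *Let $0<\lambda^-<\lambda^+<\lambda_u$. There is a partition $\zeta'$ subordinate to $W^u$ such that every $y\in\zeta'(x)$ shadows $x$ on $(-\infty,0]$ and satisfies $\Delta_j(x,y)=O(e^{\lambda^+j})$ as $j\to-\infty$.*

*Proof.* First, for almost every $x$ and every $y\in W^u(x)$,
$$\Delta_j(x,y)=o(e^{\lambda^+j})\qquad(j\to-\infty).\tag{5}$$
To see this, take a gap with rational ends. Let its lower end be positive and smaller than the decay rate of $\Delta_j(x,y)$, and let its upper end lie in $(\lambda^+,\lambda_u)$. For this gap, $y$ shadows $x$ on some half-line $(-\infty,b]$. Now let $a\to-\infty$ in (4).

Return to the given gap. Split $\Omega$ (mod $0$) into countably many Borel sets $Z$, each with a constant $L_Z$ such that on $Z$
$$\ell(T^jx)\le L_Ze^{-\lambda^+j}\quad(j\le0),\qquad \Delta_0\le\frac1{2L_Z^2}.$$
Declare $x\approx y$ if both points lie in the same $Z$ and $\Delta_j(x,y)\le e^{\lambda^+j}/(2L_Z)$ for all $j\le0$.

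If $x\approx y\approx z$, then $z$ shadows $x$ on $(-\infty,0]$, and (4) with $b=0$ and $a\to-\infty$ gives $x\approx z$. So $\approx$ is an equivalence relation. By Lusin's theorem and the criterion above, it defines a measurable partition $\zeta'$, whose atoms lie in unstable sets.

By (5), the set $W^u(x)\cap Z$ is the union over $k$ of the sets
$$\{y\in Z:\Delta_j(x,y)\le e^{\lambda^+j}/(4L_Z)\text{ for all }j<-k\}.$$
Two points of such a set are equivalent as soon as their coordinates with indices $-k,\dots,0$ are close enough. Since $K$ is compact, each of these sets meets only finitely many classes. □

*Time reversal.* The conclusions of Propositions 3, 4, and 5 are preserved when we replace $T$ by $T^{-1}$, $\Delta_j$ by $\Delta_{-j}$, and the exponents by their negatives. Our arguments about $W^u$ use only these conclusions and the local finiteness of the set of exponents. They therefore apply equally to $W^s$, even though $f$ need not be invertible.

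## 5. Preparatory lemmata

Fix a gap with $0<\lambda^-<\lambda^+$, and take $\Gamma$ and $\mathcal P$ from Proposition 5. If $a$ and $b$ are visits of $x$ and $y\in\mathcal P[a,b](x)$, then
$$\Delta_j(x,y)\le\max\{Le^{\lambda^-(j-a)}\Delta_a(x,y),\ L'e^{\lambda^+(j-b)}\}\qquad(a\le j\le b).\tag{6}$$

Write $x\sim y$ if $y\in\mathcal P(-\infty,0)(x)$ and $\Delta_j(x,y)=O(e^{\lambda^+j})$ as $j\to-\infty$. Let $\eta$ be the partition into the classes of this relation, and let $b(x)$ be the last negative visit of $x$. Letting $a\to-\infty$ in (6), we see that $x\sim y$ if and only if
$$y\in\mathcal P(-\infty,0)(x)\quad\text{and}\quad\Delta_j(x,y)\le L'e^{\lambda^+(j-b(x))}\ \text{ for all }j\le b(x).\tag{7}$$
This condition is closed on any compact set on which all the maps $x\mapsto\mathcal P(T^jx)$ are continuous. Hence $\eta$ is measurable.

The definition gives $T^{-i}\eta=\eta\vee\mathcal P[0,i)$ for $i\ge0$. By the chain rule,
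$$I(\mathcal P[i,i')\,|\,T^{-i}\eta)=\sum_{i\le j<i'}I(\mathcal P|\eta)\circ T^j.\tag{8}$$
Also $H(\mathcal P|\eta)\le H(\mathcal P|\mathcal P(-\infty,0))=h$.

We call a sequence $\gamma_n$ *admissible* if it is trivial, or has the form $\mathcal Q[-m_n,0)$, or is constantly equal to a partition subordinate to $W^u$.

LEMMA 1. *If $1/\lambda^+<s<t$ and $\gamma_n$ is admissible, then*
$$I\big(\mathcal P[sn,tn)\,\big|\,\mathcal A_n\vee\mathcal P[0,sn)\vee\gamma_n\big)\ge(t-s)H(\mathcal P|\eta)\,n-o(n).$$

*Proof.* Put $i=\lceil sn\rceil$, and let $b=sn-o(n)$ be the last visit of $x$ before $i$. By (7), every $y\in(T^{-i}\eta)(x)$ satisfies
$$\Delta_0(x,y)\le L'e^{-\lambda^+b}<n^{-3}e^{-n}$$
when $n$ is large. By (3), $I(\mathcal A_n|T^{-i}\eta)(x)=0$ for all large $n$.

By Proposition 2(b), the quantity in the lemma is at least
$$I(\mathcal P[sn,tn)\,|\,\mathcal A_n\vee T^{-i}\eta\vee\gamma_n)-o(n).$$
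We may remove $\gamma_n$ from the condition: either it is coarser than $\eta$, or Proposition 2(d) applies, because the atoms of $\eta$ lie in unstable sets. We may then remove $\mathcal A_n$ by Proposition 2(c). The lemma follows from (8) and Birkhoff's theorem. □

The reverse estimate reflects the fact that, before time $n/\lambda^-$, the initial position and the itinerary so far almost determine the current atom of $\eta$.

LEMMA 2. *If $0<s<t<1/\lambda^-$, then almost everywhere on $\Gamma$,*
$$I\big(\mathcal P[sn,tn)\,\big|\,\mathcal A_n\vee\mathcal P[0,sn)\big)\le(t-s)H(\mathcal P|\eta)\,n+o(n).$$

*Proof.* Let $p_x$ be the probability vector on $\mathcal P$ given by $\nu_{\eta(x)}$. It depends only on $\eta(x)$. Fix $0<\varepsilon<1/2$. By Lusin's theorem there is a compact set $G$ on which all the maps $x\mapsto\mathcal P(T^jx)$ and all coordinates of $p_x$ are continuous, on which $p_x(\mathcal P(x))>0$, and for which
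$$\int_{\Omega\setminus G}\big(I(\mathcal P)+\log(1/\varepsilon)\big)\,d\nu<\varepsilon .\tag{9}$$
The function $b(x)$ is continuous, hence bounded, on $G$.

We claim that there is $k>\max_G|b|$ with the following property. If $x,y\in G$ satisfy
$$y\in\mathcal P[-k,0)(x),\qquad\Delta_j(x,y)\le\max\{1/k,\,L'e^{\lambda^+(j-b(x))}\}\quad(-k\le j\le b(x)),\tag{10}$$
then $p_y(\mathcal P(x))\ge e^{-\varepsilon}p_x(\mathcal P(x))$.

Otherwise, take a limit point $(x,y)$ of counterexamples as $k\to\infty$. It satisfies (7), so $p_x=p_y$. By continuity it also satisfies $p_y(\mathcal P(x))\le e^{-\varepsilon}p_x(\mathcal P(x))$. This contradicts $p_x(\mathcal P(x))>0$ and proves the claim.

For $sn\le i<tn$ and each atom $Z$ of $\mathcal A_n\vee\mathcal P[0,i)$, we define a probability vector on $\mathcal P$. If $Z$ contains a point $y$ with $T^iy\in G$, fix one and put
$$q_i(\cdot|Z)=(1-\varepsilon)p_{T^iy}+\varepsilon\nu .$$
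Otherwise put $q_i(\cdot|Z)=\nu$. For every $x\in Z$,
$$-\log q_i(\mathcal P(T^ix)|Z)\le I(\mathcal P)(T^ix)+\log(1/\varepsilon).\tag{11}$$

Now suppose that $x\in Z\cap\Gamma$ and $T^ix\in G$. Then the point $y$ exists, and $\Delta_0(x,y)\le4e^{-n}$. Apply (6) with $a=0$ and $b$ the last visit before $i$. Its first term is at most $4Le^{(\lambda^-t-1)n}$, which tends to $0$. So for large $n$, uniformly in $i$, the pair $T^ix,T^iy$ satisfies (10). It follows that
$$-\log q_i(\mathcal P(T^ix)|Z)\le I(\mathcal P|\eta)(T^ix)+3\varepsilon.\tag{12}$$

For each atom of $\mathcal A_n\vee\mathcal P[0,sn)$, the product of the $q_i$ defines weights on $\mathcal P[sn,tn)$ with sum at most $1$. Apply Proposition 2(a), using (12) when $T^ix\in G$ and (11) otherwise. Birkhoff's theorem and (9) give the bound $(t-s)(H(\mathcal P|\eta)+4\varepsilon)n+o(n)$. Finally let $\varepsilon\to0$. □

Combining the two lemmata with Proposition 2(b), we find that for $1/\lambda^+<s<t<1/\lambda^-$ and admissible $\gamma_n$,
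$$I\big(\mathcal Q[sn,tn)\,\big|\,\mathcal A_n\vee\mathcal Q[0,sn)\vee\gamma_n\big)=(t-s)H(\mathcal P|\eta)\,n+o(n)\tag{13}$$
almost everywhere on $\Gamma$.

The left-hand side does not involve $\Gamma$, $\mathcal P$, or the gap, and any two of our sets $\Gamma$ meet in positive measure. Thus $H(\mathcal P|\eta)$ does not depend on the choice of $\Gamma$ and $\mathcal P$, and it is the same for overlapping gaps. We denote it by $h_\lambda$, for $\lambda\in(\lambda^-,\lambda^+)$. Letting $\nu(\Gamma)\to1$ shows that (13) holds almost everywhere on $\Omega$.

Time reversal defines $h_\lambda$ for negative $\lambda$. We define $d^u$ and $d^s$ by (2).

LEMMA 3. *The number $d^u$ is finite, and $h_\lambda=h$ for $0<\lambda<\lambda_u$. For $t>1/\lambda_u$ and admissible $\gamma_n$,*
$$I(\mathcal Q[0,tn)\,|\,\mathcal A_n\vee\gamma_n)=(th-d^u)\,n+o(n).\tag{14}$$

*Proof.* Let $t>0$ and $\varepsilon>0$. The reciprocals of the positive exponents can accumulate only at $0$. We can therefore cut $[0,t)$ into finitely many intervals so that (13) applies to all of them, except for some of total length less than $\varepsilon$. By Proposition 2(b) and (e), the exceptional intervals contribute between $0$ and $\varepsilon hn+o(n)$. The chain rule gives
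$$I(\mathcal Q[0,tn)\,|\,\mathcal A_n\vee\gamma_n)=n\int_0^th_{1/s}\,ds+o(n).\tag{15}$$

By Propositions 2(a) and 3 and the chain rule,
$$Dn+o(n)\ge I(\mathcal A_n)\ge I(\mathcal Q[0,tn))-I(\mathcal Q[0,tn)|\mathcal A_n).$$
Hence $\int_0^t(h-h_{1/s})\,ds\le D$ for every $t$. The integrand is nonnegative and is constant for $s>1/\lambda_u$, so it vanishes there. Now (14) follows from (15). □

## 6. Proof of the Main Theorem

*Statement 1.* Subordinate partitions exist by Proposition 6. Let $\zeta$ be any partition subordinate to $W^u$. Take $0<\lambda^-<\lambda^+<\lambda_u$, the corresponding $\Gamma$, $\mathcal P$, $\eta$, $\zeta'$, and a number $t>1/\lambda^+$. By the chain rule,
$$I(\mathcal A_n|\zeta)=I(\mathcal P[0,tn)|\zeta)-I(\mathcal P[0,tn)|\mathcal A_n\vee\zeta)+I(\mathcal A_n|\zeta\vee\mathcal P[0,tn)).$$

The first term is at most $thn+o(n)$. By Proposition 2(b) and (d), it is at least $I(\mathcal P[0,tn)|\eta)-o(n)$, which equals $thn+o(n)$ by (8) and Lemma 3. The second term is $(th-d^u)n+o(n)$ by (14).

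For the third term, let $x\in\Gamma$ and let $b$ be its last visit before $tn$. Every $y\in(\zeta'\vee\mathcal P[0,tn))(x)$ shadows $x$ on $(-\infty,b]$. Letting $a\to-\infty$ in (4), we get $\Delta_0(x,y)\le L'e^{-\lambda^+b}<n^{-3}e^{-n}$ for large $n$. Thus $I(\mathcal A_n|\zeta\vee\zeta'\vee\mathcal P[0,tn))(x)$ eventually vanishes. By Proposition 2(d), the third term is $o(n)$.

Hence $I(\mathcal A_n|\zeta)=d^un+o(n)$ on $\Gamma$, and so almost everywhere. Time reversal gives the stable case.

*Statement 2.* Choose $\lambda>0$ so that $[-\lambda,\lambda]$ contains no nonzero exponent. Fix $t>1/\lambda$ and put $\mathcal Q_n=\mathcal Q[-tn,tn)$. We have
$$I(\mathcal Q_n|\mathcal A_n)=I(\mathcal Q[-tn,0)|\mathcal A_n)+I(\mathcal Q[0,tn)\,|\,\mathcal A_n\vee\mathcal Q[-tn,0)).$$
By Lemma 3 and its time reversal, this equals $(2th-d^s-d^u)n+o(n)$. Since $I(\mathcal Q_n)=2thn+o(n)$, the chain rule yields
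$$I(\mathcal A_n)=(d^s+d^u)\,n+I(\mathcal A_n|\mathcal Q_n)+o(n).\tag{16}$$
Information is nonnegative, so the lower bound follows.

For the upper bound, apply Propositions 4 and 5 to the pair $(-\lambda,\lambda)$. Then $\pi_x$ has rank $c$. Let $x\in\Gamma$, and let $a$ and $b$ be its first and last visits in $[-tn,tn)$. For $y,z$ in the atom $Z=\mathcal P[-tn,tn)(x)$, inequality (4) gives
$$\Delta_0(y,z)\le\max\{L'e^{\lambda a},\ L'e^{-\lambda b},\ L\|\pi_x(y_0-z_0)\|\}.$$
The first two terms are less than $n^{-3}e^{-n}$ for large $n$. The set $\pi_xK$ is bounded in a space of dimension $c$. Thus $Z$ splits into $O((n^3e^n)^c)$ parts of $\Delta_0$-diameter less than $n^{-3}e^{-n}$.

A part that contains an $n$-interior point lies in a single atom of $\mathcal A_n$. Apply Proposition 2(a), giving equal weights to the atoms of $\mathcal A_n$ that contain an $n$-interior point of $Z$. We obtain $I(\mathcal A_n|\mathcal Q_n)\le cn+o(n)$ on $\Gamma$, and so almost everywhere. With (16), this proves the upper bound. When $c=0$, inequality (1) follows from the existence of the three pointwise dimensions.

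*Statement 3.* By (16), it suffices to show that $I(\mathcal A_n|\mathcal Q_n)\ge n-o(n)$. The semiflow $\varphi^s$ acts on $\Omega$ coordinatewise, commutes with $T$, and preserves $\nu$.

Give $\Omega\times[0,s_0]$ the product of $\nu$ and normalized Lebesgue measure. Let $\widetilde{\mathcal A}_n$ and $\widetilde{\mathcal Q}_n$ be the preimages of $\mathcal A_n$ and $\mathcal Q_n$ under the measure-preserving map $(x,s)\mapsto\varphi^sx$. Let $\xi$ be the partition into the segments $\{x\}\times[0,s_0]$. Proposition 2(a) and (b) hold on this space as well, and
$$I(\widetilde{\mathcal A}_n|\widetilde{\mathcal Q}_n)\ge I(\widetilde{\mathcal A}_n|\widetilde{\mathcal Q}_n\vee\xi)-o(n)\ge I(\widetilde{\mathcal A}_n|\xi)-I(\widetilde{\mathcal Q}_n|\xi)-o(n).$$
A compact regular $C^1$ arc spends time $O(e^{-n})$ in any set of diameter $4e^{-n}$. Therefore $I(\widetilde{\mathcal A}_n|\xi)\ge n-O(1)$.

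To estimate $I(\widetilde{\mathcal Q}_n|\xi)$, predict each symbol $\mathcal Q(T^j\varphi^sx)$ by giving weight $1-\delta$ to $\mathcal Q(T^jx)$ and weight $\delta/\operatorname{card}\mathcal Q$ to every other symbol. Proposition 2(a) and Birkhoff's theorem give
$$I(\widetilde{\mathcal Q}_n|\xi)\le2tn\Big(\log\frac1{1-\delta}+\theta(s)\log\frac{\operatorname{card}\mathcal Q}\delta\Big)+o(n),$$
where $\theta(s)=\nu\{x:\mathcal Q(\varphi^sx)\ne\mathcal Q(x)\}$. By Lusin's theorem and the continuity of the semiflow, $\theta(s)\to0$ as $s\to0$. Choosing first $\delta$ and then $s_0$ small, we make the coefficient of $n$ arbitrarily small. This proves the required bound. □

## 7. The case of a non-Hölder modulus

We now prove the Sharpness Theorem. The notation in this section is independent of §§4–6.

For a $1$-periodic $C^1$ function $\varphi\colon\mathbb R\to\mathbb R$, the map
$$f_\varphi(u,v)=(\varphi(u)-v,\,u)$$
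is an area-preserving diffeomorphism of $\mathbb T^2$. Its derivative is $S(\varphi'(u))$, where
$$S(s)=\begin{pmatrix}s&-1\\1&0\end{pmatrix}.$$
Every real solution of
$$u_{j+1}+u_{j-1}=\varphi(u_j)\tag{17}$$
gives an orbit $(u_j,u_{j-1})$. The linearized equation is
$$w_{j+1}+w_{j-1}=s_jw_j,\qquad s_j=\varphi'(u_j).\tag{18}$$

We work with periodic orbits whose monodromy has exponentially large norm but zero trace. Near such an orbit, an exponentially small perturbation creates a horseshoe with exponentially many branches. We then find a longer orbit of the same kind that is spread over this horseshoe, and repeat.

A *configuration* $(\varphi,u,q,\rho,b)$ consists of a smooth $1$-periodic function $\varphi$, a $q$-periodic solution $u$ of (17) with $u_0=0$, and numbers $0<\rho\le1/2$ and $b$, such that:

a. $\varphi$ is affine on each interval $[u_j-\rho,u_j+\rho]$, and $\operatorname{dist}(u_j,\mathbb Z)\ge2\rho$ if $q\nmid j$;

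b. the matrix $H=S(s_{q-1})\cdots S(s_0)$ has trace $0$;

c. the solution $p$ of (18) with $p_0=0$ and $p_1=1$ has $p_q=b$, and $|b|\ge1$.

Note that $-b$ is an entry of $H$. Since $H+H^{-1}=(\operatorname{tr}H)\,\mathrm{Id}$, condition (b) says exactly that $w_q+w_{-q}=0$ for all solutions of (18).

As $b\neq0$, every sequence $(y_i)$ has a unique *extension* $w$ that satisfies $w_{iq}=y_i$ and solves (18) at all $j$ not divisible by $q$. It has the properties
$$w_{iq+1}+w_{iq-1}-s_0w_{iq}=\frac{y_{i+1}+y_{i-1}}b,\qquad \sup|w|\le3\Lambda^{2q}\sup|y|,\tag{19}$$
where $\Lambda$ is any bound for the norms $\|S(s_j)\|$.

To check the identity, take $i=0$ and call its left-hand side $\beta$. Let $\hat w$ be the solution of (18) that agrees with $w$ on $[-q,0]$. Then $w=\hat w+\beta p$ on $[0,q]$, so $y_1+y_{-1}=\beta b$. For the inequality, let $\tilde p$ solve (18) with $\tilde p_0=1$ and $\tilde p_{-1}=0$. On $[0,q]$ we have $w=y_0\tilde p+(y_1-y_0\tilde p_q)p/b$, with $|p_j|,|\tilde p_j|\le\Lambda^q$.

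LEMMA 4. *Let $(\varphi,u,q,\rho,b)$ be a configuration and $\tau\ge32$. Let $0<r\le\rho/2$ be such that sequences bounded by $r$ have extensions bounded by $\rho/2$. Put*
$$N=\lfloor\tau/16\rfloor-1,\qquad g=r/(N+1).$$
*Let $M\ge2$, and let $(a_i)$ be an $M$-periodic sequence with $a_0=0$ and $a_1,\dots,a_{M-1}\in\{1,\dots,N\}$. Then there is a configuration $(\varphi+\psi,\,u+w,\,Mq,\,g/8,\,b')$ such that:*

1. *$w$ is the extension of a sequence $(y_i)$ in $[0,r]$ with $|y_i-a_ig|\le g/8$;*
2. *$|b'|\ge|b|(\tau-1)^{M-1}$;*
3. *$\psi$ is supported in $[-r,r]+\mathbb Z$, and for an absolute constant $C_0$,*
$$|\psi'|\le\frac{C_0\tau}{|b|},\qquad|\psi''|\le\frac{C_0\tau}{|b|\,g}.$$

*Proof.* Put $y_0=y_M=0$ and consider the equations
$$y_i=a_ig+\frac{y_{i+1}+y_{i-1}}\tau\qquad(0<i<M).$$
Since $2r/\tau\le g/8$, the right-hand side maps the cube $\{|y_i-a_ig|\le g/8\}$ into itself, and it is a contraction. Extend its fixed point $M$-periodically, and let $w$ be the extension of this sequence.

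Define $U_{-1}=0$, $U_0=1$, and $U_{i+1}=\tau U_i-U_{i-1}$. Then $U_{i+1}\ge(\tau-1)U_i$. Put $\sigma=2U_{M-2}/U_{M-1}\in(0,1)$, and set
$$b\psi(y)=\begin{cases}\tau(y-ag),&|y-ag|\le g/4,\quad 1\le a\le N,\\ y_1+y_{-1}+\sigma y,&|y|\le g/4.\end{cases}$$
Cut off each affine piece inside $\{|y-ag|<g/2\}$, using a fixed bump function rescaled by $g$, and extend $1$-periodically. On these intervals the affine pieces are bounded by $\tau g$ and their slopes by $\tau$. This gives statement 3.

By construction,
$$y_{i+1}+y_{i-1}=b\psi(y_i)\quad\text{for all }i.\tag{20}$$
If $q\nmid j$, then $u_j+w_j$ is within $\rho/2$ of $u_j$ and at distance at least $3\rho/2$ from $\mathbb Z$. Together with (19) and (20), this shows that $u+w$ solves (17) for $\varphi+\psi$. The same bounds and statement 1 give condition (a) with $g/8$ in place of $\rho$.

The coefficients $s_j$ have changed only at multiples of $q$. By (19), if $w'$ solves the new linearized equation, then $z_i=w'_{iq}$ satisfies
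$$z_{i+1}+z_{i-1}=\tau z_i\quad(M\nmid i),\qquad z_{i+1}+z_{i-1}=\sigma z_i\quad(M\mid i).$$
The trace of $S(\tau)^{M-1}S(\sigma)$ is $\sigma U_{M-1}-2U_{M-2}=0$. Hence $z_M+z_{-M}=0$, which is condition (b).

Finally, if $w'_0=0$ and $w'_1=1$, then $z_0=0$ and $z_1=b$. So $b'=z_M=bU_{M-1}$, which gives statement 2 and condition (c). □

LEMMA 5. *In Lemma 4, suppose that $\Lambda\ge1+\sup|\varphi'|+C_0\tau/|b|$. Given $m\ge1$, put*
$$\varepsilon=\tfrac14\,g\,\Lambda^{-2q}(\tau+1)^{-m}.$$
*For all sufficiently large $M$, the sequence $(a_i)$ can be chosen so that the invariant probability measure on the new periodic orbit gives mass at most $2N^{-2m}$ to every set of diameter at most $\varepsilon$.*

*Proof.* Obtain $a_1,\dots,a_{M-1}$ by repeating a de Bruijn word, that is, a cyclic word containing each block of length $2m+1$ exactly once. For large $M$, every block of this length occurs at most $2MN^{-2m-1}$ times in a period of $(a_i)$. This includes the blocks that contain $0$, each of which occurs at most once.

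Suppose that the points of the new orbit at times $j$ and $j'$ are $\varepsilon$-close. Put $i=\lfloor j/q\rfloor$ and $i'=\lfloor j'/q\rfloor$. It suffices to show that $j\equiv j'\pmod q$ and that $a_{i+l}=a_{i'+l}$ for $|l|\le m$.

The map $f_{\varphi+\psi}$ and its inverse are $\Lambda$-Lipschitz. Move both points back by $j-iq$ steps. The first coordinate of one becomes $y_i\in[0,r]$, so that of the other is within $r+g/4<3\rho/2$ of $\mathbb Z$. Its time is therefore divisible by $q$, and $j\equiv j'\pmod q$.

The differences $e_l=y_{i+l}-y_{i'+l}$ satisfy $|e_l|\le\Lambda^{2q}\varepsilon$ for $|l|\le1$. Whenever $|e_l|\le g/4$, we have $a_{i+l}=a_{i'+l}$, and then (20) gives $|e_{l+1}+e_{l-1}|\le\tau|e_l|$. Induction in both directions yields
$$|e_l|\le(\tau+1)^{|l|}\Lambda^{2q}\varepsilon\le g/4\qquad(|l|\le m).$$
Hence the symbols agree. □

*Proof of the Sharpness Theorem.* We construct configurations $(\varphi_k,u^{(k)},q_k,\rho_k,b_k)$ by repeated use of Lemma 4. The data of the step from $k$ to $k+1$ carry the index $k$. Put
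$$\Lambda=33C_0+1,\qquad C_1=3+3\log\Lambda.$$

Start from the configuration $(0,0,1,\frac12,1)$, with $\tau_0=32$ and $r_0=\frac14$. Lemma 4 applies, because for $q=1$ every sequence is its own extension. For $k\ge1$ we use
$$\delta_k=\exp(-2^{-k}q_k),\qquad\tau_k=\delta_k|b_k|,\qquad r_k=\tfrac13e^{-q_k}\Lambda^{-2q_k}.$$
At each step $k\ge1$ we first choose $m_k$ so large that the number $\varepsilon_k$ from Lemma 5 satisfies
$$\frac{\log(2N_k^{-2m_k})}{\log(\varepsilon_k/4)}\ge\frac{2\log N_k}{\log(\tau_k+1)}-\frac1k .\tag{21}$$
We then choose $M_k$ large enough for Lemma 5, and take the sequence $(a_i)$ from that lemma.

The numbers $M_{k-1}\ge2$ are also chosen so that $q_k=M_{k-1}q_{k-1}$ satisfies
$$q_k\ge8,\qquad e^{-q_k}\le\rho_k/2,\qquad e^{-q_k}\le\varepsilon_{k-1}/16\ \ (\text{if }k\ge2),\tag{22}$$
$$\delta_k\le2^{-k}\min\{1,\omega(e^{-C_1q_k})\}.\tag{23}$$
Since $\rho_k=g_{k-1}/8$ and $\varepsilon_{k-1}$ do not depend on $M_{k-1}$, condition (22) holds for all large $M_{k-1}$.

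Condition (23) is the only place where we use that $\omega$ is not Hölder. Put $\theta=2^{-k-1}/C_1$. There are arbitrarily small $t$ with $\omega(t)\ge t^\theta$. Let $q_k$ be the largest multiple of $q_{k-1}$ with $e^{-C_1q_k}\ge t$. Then
$$\omega(e^{-C_1q_k})\ge t^\theta\ge\exp\big(-2^{-k-1}(q_k+q_{k-1})\big),$$
and (23) follows if $t$ is small enough.

We check that the induction can be continued. By Lemma 4 and (23), $|\psi_0'|\le32C_0$ and $|\psi_k'|\le C_0\delta_k\le2^{-k}C_0$ for $k\ge1$. Thus $\Lambda$ is a valid constant in (19) and in Lemma 5 at every step. By (19) and (22), sequences bounded by $r_k$ have extensions bounded by $e^{-q_k}\le\rho_k/2$. Moreover,
$$|b_k|\ge\exp\big((1+2^{2-k})q_k\big)\qquad(k\ge1).\tag{24}$$
For $k=1$ this follows from $|b_1|\ge31^{q_1-1}$ and $q_1\ge8$. If it holds for $k$, then $\tau_k\ge e^{q_k}\ge32$, so Lemma 4 applies. Since $\delta_k\le1/2$, it gives
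$$|b_{k+1}|\ge(\tau_k/2)^{M_k}\ge(\delta_k^2|b_k|)^{M_k},$$
and (24) follows for $k+1$.

*Regularity.* Since $\tau_k\le|b_k|\le\Lambda^{q_k}$, we have $g_k\ge r_k/\tau_k\ge e^{-C_1q_k}$. Monotonicity and concavity of $\omega$ give $\min\{1,t/g_k\}\le\omega(t)/\omega(g_k)$. By Lemma 4 and (23), for $k\ge1$,
$$|\psi_k'(y)-\psi_k'(y')|\le2C_0\delta_k\min\{1,|y-y'|/g_k\}\le2^{1-k}C_0\,\omega(|y-y'|).$$
So $\varphi_k$ converges in $C^1$ to a function $\varphi$ of class $C^{1,\omega}$. Put $f=f_\varphi$ and $f_k=f_{\varphi_k}$.

*The measure.* The sequences $u^{(k)}$ converge uniformly to a solution $u$ of (17), and $\sup|u-u^{(k)}|\le2e^{-q_k}$. Thus the $f$-orbit $z_j=(u_j,u_{j-1})$ stays, for all times, within $4e^{-q_k}$ of the corresponding point of the $k$th periodic orbit. Let $\mu_k$ be the invariant probability measure on the latter.

It follows that the averages of any continuous function along $(z_j)$ converge, uniformly in the starting time. Hence the closure $Z$ of this orbit carries a unique invariant probability measure $\mu$. This measure is ergodic, and $\mu_k\to\mu$ weakly.

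*Hyperbolicity.* Fix $n$. Cut the monodromy matrix of the $k$th orbit into blocks of length $n$, and average over the $n$ possible positions of the cuts. All these matrices have norm at least $1$, so (24) gives
$$q_k\le\log|b_k|\le\frac{q_k}n\int\log\|df_k^n\|\,d\mu_k+2n\log\Lambda .$$
Divide by $q_k$ and let $k\to\infty$. We obtain $n^{-1}\int\log\|df^n\|\,d\mu\ge1$ for every $n$. The top exponent of $\mu$ is therefore at least $1$. Since $f$ preserves area, the other exponent is at most $-1$.

*Dimensions.* Let $z\in Z$. The closed ball of radius $8e^{-q_k}$ about $z$ contains all the points $z_j$ with $j$ in some residue class modulo $q_k$. Its measure is thus at least $1/q_k$. Since $(\log q_k)/q_k\to0$, we get $\underline d(z)=0$.

On the other hand, (22) and Lemma 5 give, for open balls,
$$\mu(B(z,\varepsilon_k/4))\le\mu_{k+1}(B(z,\varepsilon_k/2))\le2N_k^{-2m_k}.$$
As $\tau_k\to\infty$, we have $\log N_k/\log(\tau_k+1)\to1$, and (21) yields $\overline d(z)\ge2$. The reverse inequality holds almost everywhere for every finite measure on a surface. □
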